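\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}\newcommand{\M}{\mathbb M}\newcommand{\HH}{\mathbb H}
\newcommand{\CP}{\mathbb{CP}}\newcommand{\Ch}{\widehat{\mathbb C}}\newcommand{\db}{\bar\partial}
\newcommand{\SU}{\operatorname{SU}}\newcommand{\SL}{\operatorname{SL}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}

\title{The Yang--Mills measure on surfaces at large area\\ via Hecke modifications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the infrared limit of the two-dimensional $\SU(2)$ Yang--Mills measure in the holomorphic gauge. On the sphere, a Yang--Mills connection defines a random map to hyperbolic three-space. We prove that, as the area tends to infinity, this map converges to a conformally invariant map to the boundary sphere. The limit is the Cauchy transform of a white noise whose variance is the $\sqrt2$-Liouville measure. This is the level $4$ Wess--Zumino--Witten field predicted by the computations of Gaw\k{e}dzki--Kupiainen and Karabali--Nair. A local version holds on every closed surface.

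The proof starts from the fact that the measure does not detect a center vortex at large area. We show that such a vortex acts on the holomorphic bundle by a Hecke modification, so that every limit point is invariant under these modifications.

We then prove that this invariance implies the Knizhnik--Zamolodchikov equations and characterizes the limit.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Sigma$ be a closed Riemann surface with a smooth area form $\upsilon$ of total mass one. For $T>0$, the $\SU(2)$ Yang--Mills measure with area form $T\upsilon$ is formally
$$
\exp\Big(-\frac1{2T}\int_\Sigma\|F(A)/\upsilon\|^2\,\upsilon\Big)\,dA .
$$
It was first defined through its holonomies \cite{Dri,Sen,Lev}. Recent works, among them the Morse theoretical construction of Chhaibi, Dang, Guedes Bonthonneau, Rivi\`ere and T\^o \cite{CDGRT}, realize it as a random distributional connection. A main reason for wanting a connection is that one can couple the differential operators of matter fields to it, and ask what they see at large distances. The limit $T\to0$ is understood \cite{Wit,DN2}. This article is about $T\to\infty$, which is both the infrared limit and the strong coupling limit.

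In this regime the holonomy of a simple loop becomes Haar distributed. The Dirac operator $\db_A=\db+A^{0,1}$ is expected to behave very differently. On the sphere, solve $\db_AM=0$ with $M$ taking values in $\SL_2(\C)$, and put $H=M^*M$. This field is gauge invariant and takes values in $\HH^3=\SL_2(\C)/\SU(2)$. When $T=\infty$ the action formally disappears, and the chiral anomaly gives
$$
dA/\text{gauge}=\det(\db_A^*\db_A)\,dH=e^{-4S_{\rm WZW}(H)}\,dH
$$
\cite{GK,KN,KKN}. The Yang--Mills measure, which only knows about areas and has a finite correlation length, should thus produce a conformal field theory. The computation is formal, and there is no small parameter with which to justify it. Its conclusion is also specific to non-abelian groups: for $U(1)$, $\log H$ is $\sqrt T$ times the inverse Laplacian of a white noise. We prove the prediction.

\medskip
\textbf{Informal main Theorem.} \emph{As $T\to\infty$, and up to isometries of $\HH^3$, the field $H$ converges in law to an explicit random map from the sphere to $\partial\HH^3$. The limit does not depend on $\upsilon$, is conformally invariant, and satisfies the Knizhnik--Zamolodchikov equations of the level $4$ model.}
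\medskip

We never use the determinant above. The argument has three steps.
\begin{enumerate}
\item \textbf{Center vortices and Hecke modifications.} Multiplying by $-1$ the holonomy around a square of area $R^2$ barely changes the law of the field outside it when $R$ is large. We show that, seen from far away, this is a Hecke modification of the holomorphic bundle. A multiscale argument then shows that limit points exist, are non-degenerate, and are invariant under Hecke modifications.
\item \textbf{The Knizhnik--Zamolodchikov equations.} Two Hecke modifications at nearby points form an exchangeable pair. Its infinitesimal form is the Knizhnik--Zamolodchikov system, with the predicted coefficient.
\item \textbf{Identification of the limit.} Two choices of test functions in this system produce a Gaussian free field and a white noise. Together they determine the law.
\end{enumerate}

\section{Main results}

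Except in Corollary~\ref{c:surface}, $\Sigma$ is the Riemann sphere $\Ch$.

\subsection{The holomorphic gauge at large area}

In Section~\ref{s:prelim} we check that the solutions of $\db_As=0$ form a holomorphic bundle, which is almost surely trivial. A \emph{frame} is a global solution $M$ with values in $\SL_2(\C)$, and we write $H_T=M^*M$. A change of frame acts on $H_T$ by an isometry of $\HH^3$. We compactify $\HH^3$ by $\CP^1$: Hermitian forms converge to the line on which they degenerate.

Let $X$ be the Gaussian field on $\C$ with covariance $2\log(1/|z-w|)$, defined up to an additive constant. Let $\mu=e^Xdz$ be its multiplicative chaos \cite{Kah}, that is, the Liouville measure with $\gamma=\sqrt2$. Given $X$, let $W_*$ be a complex white noise with variance $\mu$, and set
\begin{equation}\label{e:vstar}
v_*(w)=\frac1\pi\int_\C\Big(\frac1{w-y}+\frac1y\Big)W_*(dy).
\end{equation}
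Only the class of $v_*$ modulo affine maps matters. It is determined by testing \eqref{e:vstar} against smooth functions of mean zero.

\begin{thm}[Infrared limit]\label{t:main}
Let $\upsilon$ be any smooth area form on $\Ch$. The frames can be chosen, using additional randomness, so that $H_T$ converges in law to $v_*$ as $T\to\infty$, for the topology of convergence in measure of maps $\Ch\to\HH^3\cup\CP^1$. Modulo M\"obius maps of the target, the law of $v_*$ is invariant under the conformal automorphisms of $\Ch$.
\end{thm}

The level sets of $v_*$ are negligible, so the theorem has consequences that do not involve the frame. The Green function of $\db_A$, or quark propagator, is $S(z,w)=M(z)M(w)^{-1}/\pi(z-w)$. For points $z_i$ with values $v_i$, write $z_{ij}=z_i-z_j$, $v_{ij}=v_i-v_j$ and
\begin{equation}\label{e:cr}
\tau=\frac{z_{12}z_{34}}{z_{13}z_{24}},\qquad \xi=\frac{v_{12}v_{34}}{v_{13}v_{24}} .
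\end{equation}

\begin{corollary}[Quark propagator]\label{c:quark}
Let $z_1,\dots,z_4$ be independent points with densities, and let $v_i=v_*(z_i)$. Then
$$
\frac{\|S(z_1,z_2)\|\,\|S(z_3,z_4)\|}{\|S(z_1,z_3)\|\,\|S(z_2,z_4)\|}\longrightarrow|\xi/\tau|\quad\text{in law.}
$$
Given the points, $\log|\xi/\tau|$ is symmetric about $-\frac12\log|\tau|$.
\end{corollary}

For $A=0$ this ratio is $|\tau|^{-1}$. In this sense the Yang--Mills field changes the decay exponent of the propagator from $1$ to exactly $1/2$.

\begin{corollary}[Other surfaces]\label{c:surface}
Let $D$ be a relatively compact disc in a holomorphic chart of any closed Riemann surface $(\Sigma,\upsilon)$. There are random holomorphic frames over $D$ in which $H_T$ converges in law to $v_*|_D$.
\end{corollary}

\subsection{Hecke fields}

Let $\ell:\Ch\to\CP^1$ be measurable. Its point values are understood as approximate limits. Given two points $z,z'$, choose a M\"obius coordinate $t$ on the source with $t(z)=0$, $t(z')=\infty$, and a M\"obius coordinate on the target in which $\ell(z)=0$, $\ell(z')=\infty$. The \emph{Hecke modification} of $\ell$ at $z,z'$ is
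$$
\mathcal H_{z,z'}\ell=t/\ell .
$$

\begin{definition}\label{d:hecke}
A Hecke field is a random measurable map $\ell:\Ch\to\CP^1$, modulo M\"obius maps of the target, whose level sets are negligible and which has the following property. For almost every $(z,z')$, the map $t/\ell$ has the same law as $\ell$, and it has approximate limits $0$ at $z$ and $\infty$ at $z'$.
\end{definition}

Theorem~\ref{t:main} follows from the next two statements.

\begin{thm}[Limit points]\label{t:limit}
Every sequence $T\to\infty$ has a subsequence along which $H_T$, in suitable frames, converges in law to a Hecke field.
\end{thm}

\begin{thm}[Rigidity]\label{t:rigid}
Modulo M\"obius maps of the target, every Hecke field has the law of $v_*$, and this law is conformally invariant. If $g$ is a smooth affine invariant function of $v_i=v_*(z_i)$, $1\le i\le n$, with compact support among distinct values modulo affine maps, then in the sense of distributions
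\begin{equation}\label{e:KZ}
\boxed{\ \partial_{z_i}\E[g]=\frac12\sum_{j\ne i}\frac{\E\big[v_{ij}^2\,\partial_{v_i}\partial_{v_j}g\big]}{z_{ij}}\ }
\end{equation}
\end{thm}

\subsection{Literature review}

Gaw\k{e}dzki and Kupiainen \cite{GK} derived the $\HH^3$ model from the volume element on connections and found its representation by Gaussian integrals. Karabali, Kim and Nair \cite{KN,KKN} based their approach to three-dimensional Yang--Mills theory on it. The same model is the predicted strong disorder limit of Dirac fermions in a non-abelian random potential \cite{Ber95,CTT}. Guillarmou, Kupiainen and Rhodes \cite{GKR} constructed it rigorously at levels $k>3$, through a Cauchy transform of white noise with multiplicative chaos variance of parameter $\gamma=2/\sqrt{k-2}$. Formula \eqref{e:vstar} is the case $k=4$ of that construction, and $1/2=1/(k-2)$ in \eqref{e:KZ}. The limiting object is therefore not new. What is new, to our knowledge, is that the Yang--Mills measure converges to it, and that Hecke invariance characterizes it.

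The closest convergence result we know is one-dimensional: Pickrell \cite{Pic} obtained invariant measures on completed loop groups as high temperature limits of Wiener measures. See Baverez \cite{Bav} for recent progress in that direction. On the Yang--Mills side, \cite{Che,CCHS,CS,CKM,DN1,CDGRT} construct the random connection at fixed area, and \cite{BCHZ} couples it to a Higgs field.

The relation between 't~Hooft operators, Hecke modifications and spectral flow is familiar in physics \cite{KW,Tes,GW}. Exchangeable pairs are due to Stein \cite{Ste}. The rooted measure used in \S\ref{ss:root} is a standard tool for multiplicative chaos \cite{Ber}.

\subsubsection{Open problems}

We treat only $\SU(2)$, and in positive genus only the local statement. The following questions are left open.
\begin{enumerate}
\item Does the theorem hold for other simple groups?
\item What is the limiting law of the holomorphic bundle in positive genus?
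\item What is the rate of convergence, and what is the density of states of the Dirac operator?
\end{enumerate}

\subsection{Organization of the article}

Section~\ref{s:prelim} defines the holomorphic bundle and proves a transversality lemma. Section~\ref{s:vortex} studies one center vortex, and Section~\ref{s:limit} proves Theorem~\ref{t:limit}. Sections~\ref{s:KZ} and~\ref{s:ident} prove Theorem~\ref{t:rigid} and do not use the Yang--Mills measure. The remaining statements are deduced in \S\ref{ss:end}.

\section{Preliminaries on the Yang--Mills measure}\label{s:prelim}

\subsection{Holonomy fields}

Let $\P_T^+$ be the law of the Yang--Mills holonomy field on $\Ch$ \cite{Sen,Lev}, which we call the \emph{even} field. On an embedded graph, the edge holonomies have density proportional to $\prod_Fp_{T\upsilon(F)}(h_{\partial F})$, where $p_t$ is the heat kernel of $\SU(2)$. The \emph{odd} field $\P^-_T$ is defined on paths in $\C$ by replacing $h_{\partial F}$ with $-h_{\partial F}$ for the face containing $\infty$. It lifts the field on the non-trivial $\operatorname{SO}(3)$-bundle \cite{Lev06}. Near $\infty$, it is the product of an ordinary field and the flat $\{\pm1\}$-valued field with monodromy $-1$.

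A \emph{Darboux square} is a square in coordinates where $T\upsilon=dx\,dy$. We use three known facts.
\begin{itemize}
\item[(F1)] The fields inside and outside a Darboux square of area $a$ are conditionally independent given the field on its boundary. The inside field has density $p_{T-a}(\pm h)/p_T(\pm I)$ with respect to the planar Yang--Mills field, where $h$ is the boundary holonomy \cite{Lev,Lev06}.
\item[(F2)] Up to gauge, the planar field on a square is the Stratonovich parallel transport of $A^{\rm ax}=\partial_x\mathcal B\,dx$, where $\mathcal B$ is an $\mathfrak{su}(2)$-valued Brownian sheet \cite{Dri}.
\item[(F3)] Fix $\alpha\in(2/3,1)$. Up to gauge, the planar field on a square of given area is the holonomy of a random one-form $A$ in the space $\Omega^1_\alpha\subset\mathcal C^{\alpha-1}$ of \cite{CCHS}, and $\|A\|_{\mathcal C^{\alpha-1}}$ has moments of all orders. Forms in $\Omega^1_\alpha$ have $\alpha$-H\"older line integrals along smooth curves, locally uniformly in the curve, and their holonomies solve Young equations.
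\end{itemize}
Fact (F3) is proved on the torus in \cite{CS}, and passes to a square by restriction. See also \cite{Che,CKM}.

\subsection{The holomorphic bundle}

Call a form as in (F3) a \emph{good gauge}. Two good gauges $A,A'$, possibly in different charts, are related on the overlap by a map $u$ which intertwines parallel transport along a countable dense family of coordinate segments. Hence $u$ is $\alpha$-H\"older and $du=uA-A'u$ as distributions. Since $\alpha>1/2$, the product $\mathcal C^\alpha\times\mathcal C^{\alpha-1}$ is well defined and obeys the Leibniz rule. So the sheaf of $\mathcal C^\alpha$ solutions of $\db_As=0$ depends only on the holonomy field, and does so locally.

On discs of radius $c(1+\|A\|_{\mathcal C^{\alpha-1}})^{-2}$, a Neumann series gives a matrix solution $m$ with $\det m=1$ and $\|m^{\pm1}\|\le2$. All other solutions are $mf$ with $f$ holomorphic. The bounded solutions therefore form a holomorphic bundle of rank two on $\Ch$. Its degree is $0$ for the even field. It is $-1$ for the odd field, whose bounded solutions are $O(|w|^{-1/2})$ at $\infty$.

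A bundle is \emph{balanced} if it is $\mathcal O(k)\oplus\mathcal O(k')$ with $|k-k'|\le1$.

\begin{lemma}[Transversality]\label{l:trans}
Let $Q\subset\widehat Q$ be concentric Darboux squares with a smooth complex structure. Take a field on $\widehat Q$ that is absolutely continuous with respect to the planar one. Along a circle in $\widehat Q\setminus Q$ surrounding $Q$, glue its bundle to a random holomorphic bundle on an exterior disc. If this exterior datum is conditionally independent of the field in $Q$ given the field in $\widehat Q\setminus Q$, then the resulting bundle $E$ on the sphere is almost surely balanced.
\end{lemma}

\begin{proof}
Twist $E$ so that its Euler characteristic is $0$ or $1$. Then balanced means $H^1(E)=0$. If $H^1(E)\ne0$, there are non-zero $e\in H^0(E)$ and $e^*\in H^0(E^*\otimes K)$. The endomorphism $e\otimes e^*$ has rank one, so it is not scalar. Thus some continuous traceless $(0,1)$-form $b$, compactly supported in $Q$, has $\int\langle e^*,be\rangle\ne0$. Adding a small multiple of $b$ to $\db_A$ lowers $\dim H^1$. By iteration, a perturbation of this type makes $E$ balanced, which is an open condition.

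We may assume that the field is planar. For $a\in\mathcal C_c^\infty(Q,\mathfrak{su}(2))$, the map $A^{\rm ax}\mapsto A^{\rm ax}+a\,dx$ is a Cameron--Martin shift which changes nothing outside $Q$. So the joint law with the exterior datum is quasi-invariant. Let $g$ be the continuous gauge transformation from the axial gauge to a good gauge $A$. By Duhamel's formula, the shifted field is the holonomy of $A+gag^{-1}dx$ along coordinate segments. Its holomorphic structure is therefore $\db_A+gag^{-1}(dx)^{0,1}$.

Take a dense sequence $(a_k)$. The complex span of the forms $ga_kg^{-1}(dx)^{0,1}$ is dense among the perturbations $b$. So for some $n$, a complex combination of the first $n$ forms gives a balanced bundle. For fixed $n$, this event is invariant under the first $n$ shifts. On it, the unbalanced parameters form a proper analytic subset of $\C^n$, which meets $\R^n$ in a null set. Quasi-invariance and Fubini's theorem conclude.
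\end{proof}

In particular, the even bundle is $\mathcal O^2$ and the odd one is $\mathcal O\oplus\mathcal O(-1)$. For the odd field, a \emph{frame} is a solution $M=(s,t)$ on $\C$ with $\det M=1$, $s=O(|w|^{-1/2})$ and $t=O(|w|^{1/2})$. A change of odd frame acts on the coordinate $v$ of $\partial\HH^3$, at the point $w$, by
\begin{equation}\label{e:odd}
v\mapsto\alpha v+\beta w+\gamma .
\end{equation}
We write $H^\pm=M^*M$ in the two cases, and use the upper half-space model of $\HH^3$.

\section{Center vortices at the microscopic scale}\label{s:vortex}

We now describe the effect of one vortex on the holomorphic bundle. In this section and the next, $a\lesssim b$ or $a=O(b)$ means that $a/b$ is tight as $T\to\infty$, and $a\ll b$ means that $a/b\to0$ in probability.

Fix $R\ge1$. Let $z$ be a random point with a density, independent of the field. Let $Q$ be a Darboux square of area $R^2$ centred at $z$, in a chart which is conformal at $z$. Let $\widehat Q$ be $Q$ enlarged by a large constant factor. Put $\zeta=(w-z)/\rho$, where $\rho\asymp T^{-1/2}$ is chosen so that $Q$ tends to a unit square. We call $\widehat Q\setminus Q$ the \emph{collar}, the field outside $Q$ the \emph{exterior}, and the field inside $Q$ a \emph{filling}.

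After rescaling, the field in $\widehat Q$ converges in total variation to the planar one, and the complex structure converges smoothly. We can thus choose holomorphic frames $m$ over most of $\widehat Q$ which converge with the field. Tight exterior data converge along subsequences, jointly with the local fields. Conditional independence given the collar survives in the limit, because the conditional law of a filling is a fixed kernel and the local fields converge in total variation. So Lemma~\ref{l:trans} applies to these limits.

\subsection{Local tightness}

\begin{lemma}\label{l:tight}
For either parity, one can choose a frame $M$, as a function of the field and of $z$, such that $M(z)\in\SU(2)$ and $m^{-1}M$ is tight in the uniform norm on $\{|\zeta|\le5\}$.
\end{lemma}

\begin{proof}
We may assume that $z$ is uniform on the round sphere. Let $s$ be a non-zero global section, chosen independently of $z$.

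\emph{Step 1: $s$ is tight up to a scalar factor.} Let $\psi_z\ge0$ be a rotation invariant bump centred at $z$, supported in $\widehat Q$ and equal to $1$ on $\{|\zeta|\le10\}$. Put $N(z)=\int\Delta\psi_z\,\log|s|$. Since $\int\psi_z\,dz$ is constant, $\int N(z)\,dz=0$.

In rescaled coordinates, $\log|s|$ is within $\log2$ of a subharmonic function on each disc of radius $r=c(1+\|A\|_{\mathcal C^{\alpha-1}})^{-2}$. A partition of unity gives $N(z)\ge-Cr^{-2}$, and (F3) then gives $\E|N(z)|\le C$. Hence the subharmonic function $\log|m^{-1}s|$ has tight Riesz mass on $\{|\zeta|\le10\}$. By the Riesz decomposition,
$$
s=e^hm\sigma\quad\text{on }\{|\zeta|<9\},
$$
where $h$ is a holomorphic function and $\sigma$ is a tight holomorphic vector whose limit points are non-zero.

\emph{Step 2: $h-h(0)$ is tight.} Take three conditionally independent fillings of the same exterior, with sections $s_i=e^{h_i}m_i\sigma_i$. The function $f=\det(s_1,s_2)$ is holomorphic outside $Q$, including at $\infty$. On the collar, $f=e^{h_1+h_2}g$ with $g=\det(m_1\sigma_1,m_2\sigma_2)$ tight.

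No limit point of $g$ vanishes identically. Indeed, the line spanned by $m_1\sigma_1$ would otherwise extend across the second filling, of which it is conditionally independent. Complete $m_1\sigma_1$ to a frame $(e,e')$ near a circle, and glue the second filling to the exterior bundle with frame $(\zeta^ke,\zeta^{-k}e')$. For large $k$ the result has a line subbundle of large degree, contrary to Lemma~\ref{l:trans}.

Choose a circle of radius close to $8$ on which the limit of $g$ has no zero. The number of zeros of $f$ outside it is minus the winding number of $g$, so it is tight. Write $f=be^k$ outside the circle, with $b$ a Blaschke product of tight degree and $k$ holomorphic. On the circle, $h_1+h_2-k=\log(b/g)$ is bounded up to an additive constant. Projecting on positive frequencies shows that $h_1+h_2$ is tight modulo constants on $\{|\zeta|\le7\}$. The same holds for the other two pairs, hence for each $h_i$.

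\emph{Step 3: the exterior bundle is tight.} After multiplication by constants, $s_1$ and $s_2$ are tight near a circle of radius close to $6$, and their determinant is bounded away from zero there. Outside this circle, $(s_1,s_2)$ degenerates at a tight number of points. Dividing by one Blaschke--Potapov factor for each of them gives a frame $\Phi$ of the exterior bundle, including at $\infty$. These factors are unitary on the circle, so $\Phi^{\pm1}$ is tight near it.

The frame $\Phi$ is conditionally independent of the third filling. The transition matrix $m_3^{-1}\Phi$ converges along subsequences, and its limit is balanced by Lemma~\ref{l:trans}. The Birkhoff factorization can be chosen continuously near a balanced loop \cite{GKr}. This gives a tight frame for the third field, which has the law of the original one. A tight constant change of frame makes $M(z)$ unitary.
\end{proof}

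\subsection{A vortex is a Hecke modification}

Multiplication by the flat $\{\pm1\}$-valued field with monodromy $-1$ around $Q$ turns an even exterior into an odd one. By the Driver--Sengupta formula, the two exterior laws differ by a density proportional to $p_{R^2}(-h)/p_{R^2}(h)$. We \emph{couple} the two parities by sampling an even exterior, and then conditionally independent even and odd fillings. The even field has law $\P_T^+$. The odd field has a density with respect to $\P^-_T$ which is bounded above and below, and which tends to $1$ as $R\to\infty$, uniformly for large $T$.

\begin{lemma}\label{l:vortex}
Let $v$ be the boundary coordinate given by the odd frame of Lemma~\ref{l:tight}, so that $H^-(z)=(0,1)$. There are a boundary coordinate $u$ for the even field, with $H^+(z)$ at tight distance from $(0,1)$, and a quadratic polynomial $\Pi$ with tight coefficients, such that the following holds. For $|\zeta|\ge3$, $H^-(w)$ is the image of $H^+(w)$ under a M\"obius map $u\mapsto v$. For tight $u,u_1$ and $|\zeta|\gg1$, this map satisfies
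\begin{equation}\label{e:vortex}
v=L_{u_1}(\zeta)+\zeta(u-u_1)\big(1+O(1/\zeta)\big)+O(1/\zeta),\qquad L_a(\zeta):=a\zeta+\Pi(a).
\end{equation}
Let $x$ be the point $u=\infty$. As $T\to\infty$ and then $\eps\to0$, the following events have vanishing probability.
\begin{itemize}
\item[(a)] A disc of $\CP^1$, chosen from the even field, $z$ and independent randomness, contains $x$ and has harmonic measure at most $\eps$ from $H^+(z)$. In particular, $u$ is tight at any point chosen in this way.
\item[(b)] An affine function $a\zeta+b$, chosen from the odd field, $z$ and independent randomness, satisfies $|a|\le C$ and $|b-\Pi(a)|\le\eps$. Here $C$ is any constant.
\end{itemize}
\end{lemma}

\begin{proof}
Let $M^\pm$ be the frames of Lemma~\ref{l:tight}. Outside $Q$, the matrix $\Gamma=\zeta^{1/2}(M^-)^{-1}M^+$ is single valued and holomorphic, with determinant $\zeta$. The growth of $M^-$ shows that $\Gamma=\operatorname{diag}(\zeta,1)\Gamma_0$ with $\Gamma_0$ holomorphic at $\infty$. By Lemma~\ref{l:tight} and the maximum principle, $\Gamma_0$ is tight on $\{|\zeta|\ge3\}$. Define $u$ by applying $\Gamma_0(\infty)$ to the coordinate of $M^+$. Then $v=\zeta\cdot(I+O(1/\zeta))u$, where the matrix acts as a M\"obius map. This gives \eqref{e:vortex}.

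If (a) failed, we would get a limit in which $x$ equals, with positive probability, a line $x_*$ that is conditionally independent of the odd filling. The exterior sections of the odd bundle are $\zeta^{-1/2}M^+f$ with $f$ holomorphic at $\infty$, and its global section has $f(\infty)\in x$. Imposing $f(\infty)\in x_*$ defines a bundle of degree $-2$. If $x=x_*$, this bundle has a section, so it is unbalanced. This contradicts Lemma~\ref{l:trans}.

For (b), the exterior sections of the even bundle are $\zeta^{-1/2}M^-(f_1,f_2)$ with $f_1=O(\zeta)$ and $f_2=O(1)$. Imposing $f_1-(a\zeta+b)f_2=O(1/\zeta)$ defines a bundle of degree $-2$, whose exterior is conditionally independent of the even filling. If $b=\Pi(a)$, the global section $u=a$ belongs to it, by \eqref{e:vortex}. We conclude in the same way.
\end{proof}

\section{Limit points are Hecke fields}\label{s:limit}

A \emph{mark} at $w$ is a boundary point sampled from the harmonic measure of $H^\pm(w)$. In the coupling, marks at points with $|\zeta|\ge3$ are transported from one parity to the other by the maps of Lemma~\ref{l:vortex}.

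The main difficulty is to show that marks do not cluster. After a Hecke modification, a cluster becomes a set on which the marks are nearly an affine function of the position. The next lemma shows that such a set persists down to the microscopic scale, where Lemma~\ref{l:vortex}(b) forbids it.

\subsection{Absence of clusters}

\begin{lemma}[Persistence]\label{l:persist}
Let $D$ be a square and $\nu$ a probability measure on $D\times\C$. Let $D_j(z)$ be the dyadic subsquare of generation $j$ containing $z$, and $\nu_{j,z}$ the law of the second coordinate given $D_j(z)$. Fix $\theta,t_0>0$ and put $t_j=2^{-j}t_0$. Call $(z,y)$ good if $|y|\le t_0/2$ and there is $J$ such that
$$
\nu_{j,z}\big(t_j/4\le|\cdot-y|\le4t_j\big)\le\theta\ \text{ for all }j\le J,\qquad\nu_{J,z}\big(|\cdot-y|\le4t_J\big)\le\theta .
$$
Then the set $S$ of good points has measure at most $2\theta$.
\end{lemma}

\begin{proof}
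The points of $S$ lying over a dyadic square where $S$ has density at most $2\theta$ have total measure at most $2\theta$. So if $\nu(S)>2\theta$, there is $(z,y)\in S$ such that the part $S_j$ of $S$ over $D_j(z)$ has density greater than $2\theta$ for all $j$.

We show by induction that the second coordinates of $S_j$ have diameter at most $t_j$. This is clear for $j=0$. If it holds up to $j$, the second condition forces $J>j$ at every point of $S_j$. For $(z',y')\in S_{j+1}$, the set $S_{j+1}$ lies within $2t_{j+1}$ of $y'$. By the first condition, more than half of it lies within $t_{j+1}/4$ of $y'$. Any two such balls meet, which completes the induction. It follows that no $J$ exists for $(z,y)$, a contradiction.
\end{proof}

\begin{lemma}\label{l:nogap}
Let $D$ be uniform among the dyadic subsquares of side $\delta=\delta_T$ of a fixed square, where $\delta\sqrt T\to\infty$. The cross-ratio of the even marks at four independent uniform points of $D$ is tight in $\C\setminus\{0,1\}$.
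\end{lemma}

\begin{proof}
Suppose not, and pass to a subsequence. Put $Z=\delta/\rho$, so that $Z\gg1$.

\emph{Step 1: a cluster and an empty annulus.} With probability bounded below, two marks are separated from the other two by an annulus of diverging modulus. By the Cauchy--Schwarz inequality, the same holds with three marks on the outer side. Call the inner points $w_1,w_2$. Send the mark at $w_1$ to infinity, and label the outer points $w_0,w_3,z$ so that the marks at $w_3$ and $z$ are the closest pair.

Now normalize the marks by $\ell(w_1)=0$, $\ell(w_0)=1$, $\ell(w_3)=\infty$. By exchangeability, if $\eta=\eta_T\to0$ slowly enough, the event
$$
\mathcal A=\big\{|\ell(w_2)|\le\eta^4,\ \ |\ell(z)|\ge1,\ \ |1-1/\ell(z)|\ge1/2\big\}
$$
has probability at least some $p>0$. Also, a further independent mark lies in $\{\eta^4<|\ell|<\eta\}$ with vanishing probability. This annulus does not depend on $z$. By Doob's inequality, the proportion of marks over $D_j(z)$ that lie in it tends to zero, uniformly in $j$.

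\emph{Step 2: a vortex at $z$.} We work on $\mathcal A$, with $R=1$. The harmonic measure from $H^+(z)$ gives mass $\gtrsim1$ to the set in which $\ell(z)$ is required to lie. By Lemma~\ref{l:vortex}(a), $|x|\gtrsim1$ and $|1-1/x|\gtrsim1$, and the coordinates $u_i$ of the marks are tight. With $\Lambda=|u_0-u_1|$, it follows that
\begin{equation}\label{e:u}
|u-u_1|\asymp\Lambda|\ell|\quad\text{for }|\ell|\le\eta .
\end{equation}

Let $L$ be the affine function interpolating the odd marks at $w_1,w_2$. By \eqref{e:vortex}, $L-L_{u_1}$ is $O(\eta^4\Lambda Z+1/Z)$ on $D$, and its slope in $\zeta$ is $Z$ times smaller. Lemma~\ref{l:vortex}(b) therefore gives $\eta^4\Lambda Z\gtrsim1$. Put
$$
y=v-L,\qquad N=|y(w_0)|\asymp\Lambda Z,\qquad t_j=\eta^22^{-j}N .
$$
The function $y/N$ is determined by the odd field and the marked points $w_0,w_1,w_2$, up to a phase. It does not depend on $z$. We claim that, for each fixed $\theta$, the point $z$ with its odd mark is good for the measure describing the marks $y$, with probability $p-o(1)$. By Lemma~\ref{l:persist} and the bounded density of the coupling, $p\le C\theta$. This is the desired contradiction.

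\emph{Step 3: the point $z$ is good.} The odd mark at $z$ is $O(1)$. So $|y(z)|\lesssim1+\eta^4N\ll t_0$. Let $J$ be the last index with $t_J\ge1/\eta$. It exists because $t_0\gtrsim\eta^{-2}$, and $2^{-J}Z\asymp\eta^{-3}/\Lambda\gg1$.

Let $j\le J$. Outside a proportion $\theta/3$ of $D_j(z)$, we have $|\zeta|\asymp2^{-j}Z$. At such points, \eqref{e:vortex} and \eqref{e:u} give, for $|\ell|\le\eta$,
$$
y(w)-y(z)=\zeta(u-u_1)(1+o(1))+O(1)+O(\eta^2t_j),\qquad|\zeta(u-u_1)|\asymp t_j|\ell|/\eta^2 .
$$
This is $\ll t_j$ if $|\ell|\le\eta^4$, and $\gg t_j$ if $|\ell|=\eta$. Since the map is M\"obius, it is also $\gg t_j$ for $|\ell|\ge\eta$. With Step 1, this proves the first condition of Lemma~\ref{l:persist}.

For the second one, consider the marks over $D_J(z)$ with $|\ell|\le\eta^4$, away from the discarded points. They satisfy $|v-L_{u_1}|\lesssim\eta^2t_J+o(1)\ll1$. Suppose that their proportion is at least $\theta/3$ with non-vanishing probability. The affine function $a\zeta+b$ interpolating two independent odd marks over $D_J(z)$ then has $a$ tight and $b-\Pi(a)\to0$, with non-vanishing probability. As $J$ is determined by $z$ and the marked odd field, this contradicts Lemma~\ref{l:vortex}(b).
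\end{proof}

\subsection{Proof of Theorem~\ref{t:limit}}

Let $z,w_1,w_2,\dots$ be independent uniform points of the sphere. Normalize the even frame by the marks at $w_1,w_2,w_3$. The joint law of a uniform point and its mark is a random probability measure on $\Ch\times\CP^1$. Along a subsequence it converges in law to a random measure $dw\,\pi_w$. By Lemma~\ref{l:nogap}, independent marks remain distinct in the limit.

Since $\delta_T$ is arbitrary in that lemma, the cross-ratio of four limiting marks in a random square of side $\delta$ is tight uniformly in $\delta$. As $\delta\to0$, these marks become independent samples of $\pi_w$. Hence, for almost every $w$, \emph{the measure $\pi_w$ is either non-atomic or a Dirac mass}.

Now insert a vortex at $z$, and let $\Lambda=|u_2-u_1|$. By Lemmas~\ref{l:nogap} and~\ref{l:vortex}(a), the numbers $(u_j-u_1)/\Lambda$ are tight and stay distinct. Lemma~\ref{l:vortex}(b), applied to the interpolant at $w_1,w_2$, gives $N:=\Lambda/\rho\gtrsim1$. Subtract $L_{u_1}$ from the odd marks and divide by $N$. By \eqref{e:vortex}, the mark at $w_j$ becomes
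\begin{equation}\label{e:limitrel}
(w_j-z)\,\frac{u_j-u_1}\Lambda+o(1).
\end{equation}
The mark at $z$ becomes $O(1/N)$, and it has a bounded conditional density when $N$ is bounded. So the second divided differences of the odd marks at $(z,w_i,w_j)$ are tight and bounded away from zero. By exchangeability under $\P_T^-$, all ratios of second divided differences are tight.

We can thus fix the freedom \eqref{e:odd} with three reference marks, and extract a limit $dw\,\pi'_w$ whose law does not depend on $R$. By \eqref{e:limitrel}, up to a map \eqref{e:odd}, $\pi'_w$ is the image of $\pi_w$ under $\ell\mapsto(w-z)/(\ell-x)$. The point $z$ is independent of $\pi$. The law of $(\pi',z)$ has a density with respect to the product law, which tends to $1$ as $R\to\infty$. So $z$ is a Lebesgue point of both families.

Suppose that $\pi_z$ is non-atomic. Then $\pi'_w$ is non-atomic for $w$ in a set of density one at $z$, and so is $\pi'_z$. But the factor $w-z$ makes $\pi'_w$ converge in density to a Dirac mass as $w\to z$. This is a contradiction. Hence $\pi_w=\delta_{\ell(w)}$ and $\pi'_w=\delta_{v'(w)}$ for random measurable maps $\ell$ and $v'$, and the level sets of $\ell$ are negligible.

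It follows that the harmonic measure of $H^+(w)$ concentrates at $\ell(w)$, that is, $H_T\to\ell$ in measure. By Lemma~\ref{l:vortex}(a), $x=\ell(z)$. Two independent odd marks at $z$ have the same limit $v'(z)$, so $N\to\infty$, and this limit is $0$ in the normalization \eqref{e:limitrel}. Letting $R\to\infty$, we obtain for almost every $z$, modulo affine maps,
\begin{equation}\label{e:root}
\frac{v'(w)-v'(z)}{w-z}\ \overset{\rm law}=\ \frac1{\ell(w)-\ell(z)} .
\end{equation}

Apply this at two points $z,z'$, with the representative $v'(z)=v'(z')=0$. The maps $\ell_1=(w-z)/v'$ and $\ell_2=v'/(w-z')$ both have the law of $\ell$. By \eqref{e:root}, both have approximate limits $0$ at $z$ and $\infty$ at $z'$. Their product is $(w-z)/(w-z')$. So $\ell$ is a Hecke field. \qed

\section{The Knizhnik--Zamolodchikov equations}\label{s:KZ}

From now on $\ell$ is an arbitrary Hecke field. We place a Lebesgue typical point at $w=\infty$, and write $v$ for $\ell$ normalized by $\ell(\infty)=\infty$. Its law $\P$ is defined modulo affine maps. When a representative is needed, we take $v(w_a)=0$ and $v(w_b)=1$ at two typical points. All statements hold for almost every choice of the points involved. We write $v_j=v(z_j)$ and $q_{ij}=v_{ij}/z_{ij}$.

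\subsection{An exchangeable pair}

Let $x=v(z)$, $x'=v(z')$ and $c=(z'-z)/(x'-x)$. A representative of $\mathcal H_{z,z'}v$ is
\begin{equation}\label{e:pair}
\tilde v(w)=v(w)+\frac{c\,(v(w)-x)(v(w)-x')}{w-z-c\,(v(w)-x)} .
\end{equation}
It is the image of $v(w)$ under the M\"obius map with fixed points $x,x'$ and multiplier $(w-z)/(w-z')$. By Definition~\ref{d:hecke}, $\tilde v(z)=x'$ and $\tilde v(z')=x$.

Let $\M$ be the $\sigma$-finite measure on maps obtained by composing $v$ with a Haar distributed M\"obius map. Since \eqref{e:pair} commutes with M\"obius maps, it preserves $\M$.

Taking $z'=\infty$ shows that $(w-z)/(v(w)-v(z))$ has law $\P$ and vanishes at $z$. So, with $\Delta_hv=v(z+h)-v(z)$,
\begin{equation}\label{e:small}
\Delta_hv\to0\quad\text{and}\quad h/\Delta_hv\to0\quad\text{in }dz\otimes\P\text{-measure},
\end{equation}
as $h\to0$ outside a null set. In particular $\db v$ does not vanish on any disc.

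\begin{lemma}\label{l:phase}
The phase $\omega_h=\overline{\Delta_hv}/\Delta_hv$ tends weakly to $0$ in $L^\infty(dz\otimes\P)$.
\end{lemma}

\begin{proof}
Let $\beta(z,v)$ be a weak limit point. Perform \eqref{e:pair} at $z_2,z_3$. By \eqref{e:small}, increments at $z_1$ are multiplied, to leading order, by
$$
\lambda=\frac{\partial\tilde v}{\partial v}(z_1)=\frac{v_{23}^2/z_{23}}{z_{12}z_{13}z_{23}D^2},
$$
where $D$ is the second divided difference of $v$ at $z_1,z_2,z_3$. Hence $\beta(z_1,\tilde v)=\beta(z_1,v)\bar\lambda/\lambda$, up to the affine renormalization of $\tilde v$.

Take $z_i=z+rt_i$ for $1\le i\le5$, and let $r\to0$. Then $\tilde v\to v$ in measure, the renormalization tends to the identity, and $\tilde v$ has the law of $v$. By Lusin's theorem, $\beta(z_1,\tilde v)-\beta(z_1,v)\to0$ in measure. So $\lambda$ is asymptotically real on $\{\beta(z,v)\ne0\}$, for every ordered triple. The denominator of $\lambda$ is antisymmetric. Thus all the numbers $v_{ij}^2/z_{ij}$ have asymptotically the same phase modulo $\pi$.

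If $\beta\not\equiv0$, we rescale and take a limit. For almost every $t\in\C^5$ we get a non-constant vector $(v_i)$ with $v_{ij}^2/t_{ij}\in\R$ for all $i\ne j$. This condition is closed, so it holds for all $t$ with distinct entries.

Take $t_1,t_2,t_3$ real and $t_4,t_5$ in the upper half-plane. The differences of $v_1,v_2,v_3$ lie in $\R\cup i\R$. After a translation and possibly a multiplication by $i$, these three numbers are real. For $n=4,5$ and $k\le3$, the condition reads
$$
v_k=\operatorname{Re}v_n-\frac{\operatorname{Re}t_n-t_k\pm|t_n-t_k|}{\operatorname{Im}t_n}\operatorname{Im}v_n .
$$
Either all five values coincide, or $v_{12}/v_{23}$ equals one of eight non-constant real analytic functions of $t_n$, both for $n=4$ and for $n=5$. The latter fails for generic $t_5$.
\end{proof}

\begin{prop}\label{p:KZ}
Let $g(x,v_1,\dots,v_n)$ be smooth on $(\CP^1)^{n+1}$, and zero unless $(v_1,v_2,v_3)$ lies in a compact set of distinct triples. With $x=\ell(z)$ and $v_j=\ell(z_j)$, we have in the sense of distributions in $z$
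\begin{equation}\label{e:KZM}
\partial_z\M[g]=\frac12\sum_j\frac{\M\big[(x-v_j)^2\partial_x\partial_{v_j}g\big]}{z-z_j}.
\end{equation}
One of the $z_j$ may be $\infty$, in which case its term is absent.
\end{prop}

\begin{proof}
Put $\Psi(z)=\M[g]$, $z'=z+h$ and $\mathbf v=(v_j)$, with $z$ away from the $z_j$. Since \eqref{e:pair} preserves $\M$ and exchanges $x$ and $x'$,
$$
2\big(\Psi(z')-\Psi(z)\big)=-\M\Big[\big(g(x',\tilde{\mathbf v})-g(x,\tilde{\mathbf v})\big)-\big(g(x',\mathbf v)-g(x,\mathbf v)\big)\Big].
$$
Let $d$ be the spherical distance from $x$ to $x'$. Each $\tilde v_j$ is within $C|h|/d$ of $v_j$. So the integrand is at most $C|h|$, and it is supported on a set of bounded measure.

Put $J=\sum_j\frac{(v_j-x)^2}{z_j-z}\partial_{v_j}$. By \eqref{e:small} and Taylor's formula, the integrand divided by $h$ equals
$$
J\partial_xg+\omega_h\,J\db_xg+\frac{\bar h}h\big(\bar\omega_h\,\bar J\partial_xg+\bar J\db_xg\big)+o(1)\quad\text{in measure}.
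$$
Integrate against a test function of $z$, average over the argument of $h$, and let $h\to0$. By Lemma~\ref{l:phase}, only the first term survives, and we get $2\partial_z\Psi=-\M[J\partial_xg]$. As $\Psi$ is bounded, the identity extends across the $z_j$.
\end{proof}

The operator $(x-v_j)^2\partial_x\partial_{v_j}$ commutes with M\"obius maps. Multiplying an invariant function by a cutoff and averaging over the group, we deduce that \eqref{e:KZM} holds under $\P$ for invariant functions. With $z_j=\infty$ for one $j$, this gives \eqref{e:KZ}.

\subsection{Moments of cross-ratios}

With the notation \eqref{e:cr}, the modification at $z_2,z_3$ shows that
\begin{equation}\label{e:sym}
\xi\overset{\rm law}=\tau/\xi .
\end{equation}
Fix $z_2,z_3,z_4$ and use $\tau$ as a coordinate for $z_1$. A \emph{Whitney disc} is a disc in the $\tau$-plane whose radius is a fixed small multiple of its distance to $\{0,1\}$.

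\begin{lemma}\label{l:tail}
On every Whitney disc, the average of $\E|\xi|^{3/2}=\E|\tau/\xi|^{3/2}$ is at most $C(1+|\tau|)^{3/2}$.
\end{lemma}

\begin{proof}
Send $z_2,z_4,z_3$ and their values to $0,1,\infty$. Then \eqref{e:KZM} reads
$$
2\partial_\tau\E[g(\xi)]=\E\Big[\frac{\xi^2}\tau\,\partial\big((\xi-1)\partial g\big)-\frac{(\xi-1)^2}{\tau-1}\,\partial(\xi\partial g)\Big].
$$
For small $r$, take $g=\chi(\xi)\,r^2\,\bar\xi^{-1}\log(1+|\xi|^2/r^2)$, where $\chi$ is a cutoff equal to $1$ near $0$. There $\partial(\xi\partial g)=r^4/(r^2+|\xi|^2)^2$, while everywhere
$$
|g|+|\xi\partial g|+|\xi^2\partial^2g|\le Cr^2\log(1/r)/(r+|\xi|).
$$
Multiply the equation by $\tau-1$ and by a bump adapted to a Whitney disc $B$ in $\{|\tau|\ge1/4\}$. This gives
$$
\int_B\P(|\xi|<r)\le Cr^2\log(1/r)\int_{2B}\E\frac1{r+|\xi|}.
$$
A first use bounds the average of $\P(|\xi|<r)$ by $Cr\log(1/r)$. A second use bounds it by $Cr^2\log^3(1/r)$. So $\E|\xi|^{-3/2}$ is bounded on average for $|\tau|\ge1/4$, and \eqref{e:sym} gives the claim there. For small $\tau$, exchange the labels so that $(\tau,\xi)$ becomes $(1/\tau,1/\xi)$.
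\end{proof}

In the integrals below, we first integrate over a point of the closest pair, and the weights are comparable to constants on the corresponding Whitney discs. We may thus use Lemma~\ref{l:tail} as a pointwise bound. In particular, $\E\int_K|v|<\infty$ for bounded $K$.

The lemma also extends \eqref{e:KZ} to functions of the variables $\log(v_{jk}/v_{ab})$ which, with their derivatives, grow at most linearly. Indeed, the right-hand side then involves only the quantities
$$
\frac1{z_{ij}}\,\frac{v_{ij}^2}{v_{ik}v_{jl}}=\frac1{z_{ij}}\Big(\frac{v_{ij}}{v_{jl}}-\frac{v_{ij}}{v_{ik}}+\frac{v_{ij}v_{kl}}{v_{ik}v_{jl}}\Big),
$$
with logarithmic coefficients. These are locally integrable in the positions. So the cutoffs $\chi(n^{-1}\log|v_{jk}/v_{ab}|)$ can be removed by dominated convergence.

\section{Identification of Hecke fields}\label{s:ident}

Put $W=\db v$. Fix an open disc $K$ centred at $0$, and let $[W]$ be the class of $W|_K\in H^{-3}(K)$ modulo scalars. We first extract a Gaussian free field from $v$, and then find the conditional law of $[W]$.

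\subsection{The Gaussian free field}

Let $\kappa_\eps$ be a radial mollifier with compact support. For $f\in\mathcal C_c^\infty(\C)$ of mean zero, set
$$
X_\eps(f)=\iint f(z)\,\kappa_\eps(h)\log|\Delta_hv(z)|^2\,dz\,dh .
$$
Call $G\in\mathcal C^\infty(\C,\C)$ \emph{admissible} if it is holomorphic near $\infty$ and vanishes at $\infty$. Put $g=2\operatorname{Re}G$ and $f_G=-\Delta g/4\pi$. Every real $f\in\mathcal C_c^\infty$ of mean zero is of the form $f_G$.

\begin{prop}\label{p:GFF}
The variables $X_\eps(f)$ converge in $L^1$ to a centred Gaussian field $X$ with covariance $2\log(1/|z-w|)$. For admissible $G$, the law of $([e^GW],X+g)$ is the law of $([W],X)$ weighted by $\exp\big(X(f_G)-\frac12\E X(f_G)^2\big)$.
\end{prop}

\begin{proof}
Let $p=\db G/\pi$, and define
$$
Vv(w)=\int p(z)\,\frac{v(w)-v(z)}{w-z}\,dz,\qquad\text{so that}\qquad\db(Vv)=GW .
$$
Denote by $D$ the real derivative in the direction $Vv$.

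\emph{Step 1: integration by parts.} Let $F$ be an invariant function of the values at points $z_j$, $j\ge3$. Apply \eqref{e:KZ} to $F\log|v_{12}/v_{ab}|^2$, in $z_1$ and in $z_2$, and add the results. The terms coupling $1$ and $2$ cancel, and we find
\begin{equation}\label{e:two}
(\partial_{z_1}+\partial_{z_2})\,\E\big[F\log|v_{12}/v_{ab}|^2\big]=\frac12\sum_j\E[U_j\,\partial_{v_j}F],\qquad U_j=q_{1j}+q_{2j}-\frac{q_{1j}q_{2j}}{q_{12}} .
\end{equation}
A direct computation gives
\begin{equation}\label{e:U}
\frac{U_3-U_4}{v_{34}}=\frac1{z_{31}}\Big(1-\frac{q_{14}}{q_{34}}\Big)\Big(1-\frac{q_{23}}{q_{12}}\Big)+\frac1{z_{42}}\Big(1-\frac{q_{23}}{q_{34}}\Big)\Big(1-\frac{q_{14}}{q_{12}}\Big).
\end{equation}
We integrate \eqref{e:two} against $p(z_1)\kappa_\eps(z_{21})$, and use \eqref{e:U} in two situations.

First, let $z_3,z_4$ be fixed. Each monomial of \eqref{e:U} with $q_{12}$ in the denominator is of the form $\pm\tau/\xi$, for a quadruple (possibly containing $\infty$) in which $z_1,z_2$ is a close pair. By \eqref{e:sym} it tends to $0$ in measure. By Lemma~\ref{l:tail} it is bounded in $L^{3/2}$, for the weights $1/|z_{31}|$ and $1/|z_{42}|$. So these terms vanish in $L^1$, and the remaining ones give the vector field $V$.

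Second, let $z_3,z_4$ be integrated against $f(z_3)\kappa_{\eps'}(z_{43})$. The same argument now removes the terms with $q_{34}$ in the denominator as well. Only $1/z_{31}+1/z_{42}$ remains, and it contributes $\int fG$.

Approximating $X_{\eps'}(f)$ by empirical means, we may let $F$ depend on it. Adding the conjugate identity, we obtain
\begin{equation}\label{e:IBP}
\E\big[X_\eps(f_G)\,F\,\Xi\big]=\E\Big[\Xi\,DF+F\sum_k\partial_k\Xi\int gf_k\Big]+o(1)
\end{equation}
as all the scales tend to zero. Here $F$ is a smooth compactly supported function of finitely many normalized values, or $F=1$. The function $\Xi$ is smooth, is bounded with its derivatives, and is evaluated at finitely many variables $X_{\eps_k}(f_k)$.

\emph{Step 2: the field $X$.} Take $F=1$ and $\Xi=\arctan\big(X_\eps(f_G)-X_{\eps'}(f_G)\big)$. Subtracting \eqref{e:IBP} at the scales $\eps$ and $\eps'$ shows that $X_\eps(f_G)$ is Cauchy in $L^1$. Its limit satisfies \eqref{e:IBP} with no error term. In particular $\E[X\Xi(X)]=\sigma^2\E[\Xi'(X)]$ for $X=X(f_G)$ and $\sigma^2=\int gf_G$. This is Stein's characterization of the centred Gaussian law, and $\sigma^2$ is the stated variance.

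\emph{Step 3: the flow.} The ratios $(Vv_j-Vv_k)/v_{jk}$ are integrable by Lemma~\ref{l:tail}. Removing logarithmic cutoffs, we extend \eqref{e:IBP} to bounded $\mathcal C^1$ functions of normalized values with bounded derivative. Both $v$ and $Vv$ belong to $L^1(\P;L^1(K))$. So by the law of large numbers, the identity extends to such functions of $W/v_{ab}\in H^{-3}(K)$. A last cutoff, in $\log\|W/v_{ab}\|$, extends it to $\mathcal C^1$ functions $F([W])$ that are bounded with bounded derivative on the unit sphere.

This class is preserved by the flow $W\mapsto e^{tG}W$, and $DF$ is bounded on it. As $X$ is Gaussian, we may also insert exponential factors. Then \eqref{e:IBP} says that
$$
t\mapsto\E\Big[e^{-tX(f_G)-t^2\sigma^2/2}\,F([e^{tG}W])\,\Xi(X+tg)\Big]
$$
has zero derivative. This is the second claim.
\end{proof}

\subsection{Moving the pole}\label{ss:root}

Let $\P_z$ be the law of $1/(\ell-\ell(z))$ modulo affine maps. By Hecke invariance at $(z,\infty)$, it is also the law of $v^z(w)=(v(w)-v(z))/(w-z)$.

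Normalize $X$ by $X(\varrho)=0$, where $\varrho$ is a radial probability density supported in an annulus far from $K$. Let $\mu$ be the limit on $K$ of $\exp(X*\kappa_\eps-\frac12\E(X*\kappa_\eps)^2)\,dz$. Since $\gamma=\sqrt2<2$, the convergence holds in $L^1$, and $\mu(K)$ has moments of order less than $2$ \cite{Kah,Ber}. The variance does not depend on $z\in K$, so $\mu$ is a multiple of the measure in \eqref{e:vstar}.

\begin{lemma}\label{l:palm}
For bounded measurable $F$,
$$
\int_K\E_z\big[F(z,[W])\big]\,dz=\E\int_KF(z,[W])\,\mu(dz).
$$
\end{lemma}

\begin{proof}
We may assume that $F$ is continuous. Let $f_G=\kappa_\eps(\cdot-z)-\varrho$. On $K$, we have $e^{g/2}=C/|w-z|$ outside $B(z,\eps)$, and the imaginary part of $G$ is arbitrary. By Proposition~\ref{p:GFF} and the convergence of the chaos, it suffices to choose $\operatorname{Im}G$ so that $[e^GW]\to[\db v^z]$ in $dz\otimes\P$-measure.

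Put $\phi=C^{-1}e^{g/2}e^{-i\arg(w-z)}$. Then
$$
\phi W=\db\big(\phi\,(v-v(z))\big)-(v-v(z))\,\db\phi .
$$
The first term tends to $\db v^z$. The function $\db\phi$ is supported in $B(z,\eps)$ and is $O(1/\eps|w-z|)$. So the second term tends to $0$ in $L^1$ for almost every $z$.

For fixed $\eps$, replace $-\arg(w-z)$ by a smooth real function that agrees with it outside the $\eta$-neighbourhood of a horizontal half-line from $z$. This changes $\phi$ by a bounded function supported in that neighbourhood. Its horizontal derivative tends to $0$ in $L^1$. Its vertical derivative is $O(1/\eta+1/|w-z|)$ and has zero integral on vertical lines. After averaging over $z$, it therefore only tests the $L^1$ modulus of continuity of $v$ at distance $\eta$. So the change in $\phi W$ tends to $0$ in $H^{-3}(K)$ as $\eta\to0$.
\end{proof}

\subsection{The white noise}

\begin{prop}\label{p:noise}
Given $X$, the law of $[W]$ is that of a complex white noise with variance $\mu$, modulo scalars.
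\end{prop}

\begin{proof}
\emph{Step 1: a second integration by parts.} Disintegrate $\M$ along $x=\ell(z)$. In the coordinates $(x,\beta,\beta+\alpha)$ given by the images of $\infty,0,1$, Haar measure is
$$
\frac{d^2x\,d^2\beta\,d^2\alpha}{|x-\beta|^2\,|x-\beta-\alpha|^2\,|\alpha|^2}.
$$
So $|x|^4$ times the conditional measure converges, as $x\to\infty$, to $\M_z:=\P_z\otimes d^2\alpha\,d^2\beta/|\alpha|^2$.

Apply \eqref{e:KZM} to $\bar x\,\chi(|x|^2/r^2)F(\mathbf v)$ and let $r\to\infty$. Since $\int\chi'(|x|^2/r^2)r^{-2}d^2x=-\pi$, we get for $f\in\mathcal C_c^\infty(K)$
\begin{equation}\label{e:stein}
\M\big[\overline{W(f)}\,F\big]=\frac{\pi^2}2\int\bar f(z)\,\M_z[D_zF]\,dz,\qquad D_z=\sum_j\frac{\partial_{v_j}}{\pi(z_j-z)} .
\end{equation}
Here $D_z$ is the holomorphic derivative along $W\mapsto W+\delta_z$.

Fix linearly independent $f_1,\dots,f_n\in\mathcal C_c^\infty(K)$, and put $\lambda_k=W(f_k)$. The coefficients of $D_z$ are deterministic. So by the law of large numbers, \eqref{e:stein} extends to smooth compactly supported functions $\Phi$ of $\lambda$ and of three distinct values at points outside $\overline K$. We have $D_z\lambda_k=f_k(z)$. Computing $\M[\bar\lambda_a\lambda_b\Phi]$ with \eqref{e:stein} and with its conjugate gives
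\begin{equation}\label{e:rot}
\int_K\M_z\big[\lambda_b\,\bar f_a(z)\,D_z\Phi-\bar\lambda_a\,f_b(z)\,\bar D_z\Phi\big]\,dz=0 .
\end{equation}

This vector field commutes with affine maps. Averaging over them, we may replace $\M_z$ by $\P_z$ when $\Phi$ is invariant. We then remove the dependence on the three values by cutoffs in $\log(|v_{ij}|/|\lambda|)$. This is allowed because $|\lambda|/|v_{ij}|$ is integrable under $dz\,\P_z$, by Lemma~\ref{l:tail}. So \eqref{e:rot} holds under $\P_z$ for every smooth $\Phi$ on $\CP^{n-1}$, with the integrand set to $0$ when $\lambda=0$.

\emph{Step 2: conditioning on $X$.} By Lemma~\ref{l:palm}, $\E[\mathcal I]=0$, where
$$
\mathcal I=\sum_k\Big(\lambda_b\,\mu(f_k\bar f_a)\,\partial_{\lambda_k}\Phi-\bar\lambda_a\,\mu(f_b\bar f_k)\,\db_{\lambda_k}\Phi\Big).
$$
Replacing $(W,X)$ by $(e^GW,X+g)$ in $\mathcal I$ has the same effect as replacing each $f_k$ by $e^Gf_k$, up to a constant factor. So the mean remains zero. By Proposition~\ref{p:GFF}, $\E[e^{X(f)}\mathcal I]=0$ for every real $f$ of mean zero. Hence $\E[\mathcal I\,|\,X]=0$.

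In a basis of the span of the $f_k$ that is orthonormal in $L^2(\mu)$, these vector fields become $\lambda_b\partial_{\lambda_a}-\bar\lambda_a\db_{\lambda_b}$. They span the complexified Lie algebra of $U(n)$. So, given $X$ and $\lambda\ne0$, the point $[\lambda]\in\CP^{n-1}$ is uniformly distributed in this basis, as it is for white noise. Since $W|_K\ne0$, enlarging the family shows that $\lambda\ne0$ almost surely.
\end{proof}

\subsection{End of the proofs}\label{ss:end}

\begin{proof}[Proof of Theorem~\ref{t:rigid}]
As $K$ is arbitrary, $W$ has the law of $W_*$ modulo scalars. It remains to recover $v$ from $W$. By \eqref{e:sym}, $v(y)/y$ has the law of $1/v(y)$, up to deterministic constants. This tends to $0$ in density as $y\to\infty$. By Lemma~\ref{l:tail}, the average of $|v(y)/y|$ over $\{r<|y|<2r\}$ therefore tends to $0$ in $L^1$.

If $\psi\in\mathcal C_c^\infty$ has mean zero, its Cauchy transform is $O(|y|^{-2})$. Integration by parts against a cutoff at radius $r$ then gives
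$$
\int\psi\,v=\lim_{r\to\infty}\frac1\pi\int\chi(y/r)\Big(\int\frac{\psi(w)}{w-y}\,dw\Big)W(dy)\quad\text{in probability.}
$$
This is \eqref{e:vstar}. So $v$ has the law of $v_*$ modulo affine maps.

The argument applies to almost every choice of the point at infinity. Thus $\ell\circ\phi$ has the law of $v_*$ for almost every conformal automorphism $\phi$. Every automorphism is a quotient of two such $\phi$. Hence this law is conformally invariant, and it is the law of $\ell$. Equation \eqref{e:KZ} was proved in Section~\ref{s:KZ}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Theorems~\ref{t:limit} and~\ref{t:rigid}, all subsequential limits have the law of $v_*$, modulo M\"obius maps. So $H_T$, normalized by three independent marks, converges to $v_*$ normalized at three independent points. A further random change of frame gives the statement.
\end{proof}

\begin{proof}[Proof of the corollaries]
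We have $\|M(z_i)M(z_j)^{-1}\|=e^{d_{ij}/2}$, where $d_{ij}$ is the hyperbolic distance from $H_T(z_i)$ to $H_T(z_j)$. When four points of $\HH^3$ converge to distinct boundary points, $\exp\frac12(d_{12}+d_{34}-d_{13}-d_{24})$ converges to $|\xi|$. With \eqref{e:sym}, this proves Corollary~\ref{c:quark}.

For Corollary~\ref{c:surface}, embed $D$ conformally in $\Ch$ and extend its area form. By the Driver--Sengupta formula, the two holonomy fields restricted to $D$ have a relative density which tends uniformly to $1$. They can thus be coupled to agree with probability tending to one. We conclude by restricting the frames of Theorem~\ref{t:main} to $D$.
\end{proof}

\end{document}
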